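\documentclass[12pt]{article}

\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\LL}{\mathrm L}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\inv}{^{-1}}
\newcommand{\act}{\curvearrowright}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\ba}{\mathbf a}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theoremi}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
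\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem*{remark}{Remark}
\newenvironment{cproof}{\begin{proof}[Proof of the claim]}{\end{proof}}

\title{On superrigid subrelations of the hyperfinite equivalence relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The orbit equivalence relation of a free ergodic action of an infinite amenable group remembers neither the group nor the action. We show that marking the orbits of one subgroup can make it remember both. Let $\Gamma$ be a finitely generated amenable linear group, and let $\Lambda$ be an infinite Zariski closed subgroup containing no nontrivial normal subgroup of $\Gamma$. Our main result is that for every Bernoulli shift of $\Gamma$, the inclusion $\cR_\Lambda\subseteq\cR_\Gamma$ determines $\Gamma$, $\Lambda$ and the action, among all free actions of all countable groups. So does the associated subfactor of the hyperfinite II$_1$ factor. We also classify the inclusions coming from Bernoulli shifts of polycyclic groups and their infinite subgroups, prove a cocycle superrigidity theorem valid for every amenable group, and show that entropy is an invariant of inclusions of the above type for arbitrary free ergodic actions. The rigidity is a consequence of amenability, through a count of zero-patterns of polynomials along Følner sets.
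\end{abstract}

\section{Introduction}

A free probability measure-preserving (p.m.p.) action of a countable group $\Gamma$ on a standard probability space $(X,\mu)$ has an orbit equivalence relation $\cR_\Gamma$. For many non-amenable groups this relation determines the group and the action, up to finite groups. This is \emph{orbit equivalence superrigidity}. It was discovered by Furman for higher rank lattices \cite{Fur99}, building on Zimmer's work \cite{Zim84}, and then by Popa for Bernoulli shifts of property (T) groups \cite{Pop07} and by Kida for mapping class groups \cite{Kid10}. In some cases even the von Neumann algebra $\LL^\infty(X)\rtimes\Gamma$ determines the action, see e.g.\ \cite{Ioa11,HPV13}. Amenable groups lie at the other extreme. By the theorems of Dye and Ornstein--Weiss \cite{Dye59,OW80}, all free ergodic actions of all infinite amenable groups produce the same hyperfinite equivalence relation $\cR_0$.

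The next problem is to classify the \emph{subequivalence relations} of $\cR_0$ up to automorphisms of $\cR_0$. The known classification results follow the pattern of Dye's theorem. Ergodic subrelations of finite index \cite{Ger87,Ham00}, normal ones \cite{FSZ89} and more generally quasinormal ones \cite{Dan98} are classified by a group or a pair of groups, and no action survives as an invariant. Danilenko also showed that ergodic subrelations need not be quasinormal \cite{Dan98}. In Kechris' Polish space $\Sub(\cR_0)$ of subequivalence relations \cite{Kec}, Le Maître proved that every ergodic subrelation of infinite index has a dense orbit \cite{LM24}. So any two of these are approximately conjugate, and our starting point was to ask how far they are from being conjugate.

We show that they can be as far as possible: superrigidity occurs inside $\cR_0$, for the most classical amenable groups. Two inclusions of equivalence relations are \emph{isomorphic} if one isomorphism of probability spaces matches both the large relations and the small ones. The \emph{core} of a subgroup $\Lambda\leq\Gamma$ is $\bigcap_{\gamma\in\Gamma}\gamma\Lambda\gamma\inv$. An action of an amenable group has \emph{completely positive entropy} (c.p.e.) if all its nontrivial factors have positive entropy. Nontrivial Bernoulli shifts are the basic examples.

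\begin{theoremi}[see Thm.~\ref{thm: superrigid} and Cor.~\ref{cor: subfactor}]\label{thmi: main}
Let $\Gamma$ be a finitely generated amenable linear group, let $\Lambda\leq\Gamma$ be an infinite Zariski closed subgroup with trivial core, and let $\Gamma\act(X,\mu)$ be a free c.p.e.\ action. Let $\Lambda'\leq\Gamma'$ be \emph{any} countable groups and $\Gamma'\act(X',\mu')$ \emph{any} free p.m.p.\ action. The following are equivalent:
\begin{enumerate}[(i)]
\item the inclusions $\cR_\Lambda\subseteq\cR_\Gamma$ and $\cR_{\Lambda'}\subseteq\cR_{\Gamma'}$ are isomorphic;
\item the inclusions of von Neumann algebras
\[\LL^\infty(X)\rtimes\Lambda\subseteq\LL^\infty(X)\rtimes\Gamma\quad\text{and}\quad\LL^\infty(X')\rtimes\Lambda'\subseteq\LL^\infty(X')\rtimes\Gamma'\]
are isomorphic;
\item the two actions are conjugate via an isomorphism $\Gamma\to\Gamma'$ which takes $\Lambda$ onto $\Lambda'$.
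\end{enumerate}
\end{theoremi}

We actually describe all isomorphisms, including stable ones. This computes the stabilizer of $\cR_\Lambda$ in $\Aut(\cR_0)$ and shows that both inclusions have trivial fundamental group, although each relation and each factor involved has fundamental group $\mathbb R_{>0}$.

\begin{example}\label{ex: affine}
Let $\Gamma$ be the lamplighter group $\mathbb F_p[s^{\pm1}]\rtimes\Z$, the Baumslag--Solitar group $\Z[1/n]\rtimes\Z$ with $n\geq2$, or $\Z^2\rtimes_A\Z$ with $A$ hyperbolic. These are groups of affine transformations, and $\Lambda=\Z$ is the stabilizer of the origin, so Theorem~\ref{thmi: main} applies. Thus the position in $\cR_0$ of the orbits of a single transformation determines $\Gamma$ and, for a Bernoulli shift, the entropy of the base. Note that here distinct conjugates of $\Lambda$ intersect trivially, so no information can be read from their intersections.
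\end{example}

\begin{example}\label{ex: polycyclic}
Every subgroup $\Lambda$ of a virtually polycyclic group $\Gamma$ is Zariski closed in $\Gamma$ for some faithful linear representation of $\Gamma$ (see \cite[Chap.~5]{Seg83}). So for these groups, Theorem~\ref{thmi: main} applies to \emph{every} infinite subgroup with trivial core.
\end{example}

Say that the pair $(\Gamma,\Lambda)$ is \emph{algebraic} if $\Lambda$ is the preimage of an algebraic subgroup under a finite dimensional representation of $\Gamma$. Allowing an arbitrary core, we get a complete classification, with no intermediate behavior between rigidity and Dye's theorem.

\begin{theoremi}[see Sec.~\ref{sec: classification}]\label{thmi: classification}
Let $(\Gamma,\Lambda)$ and $(\Gamma',\Lambda')$ be algebraic pairs of countably infinite amenable groups, with cores $K$ and $K'$. Let $\Gamma\act X$ and $\Gamma'\act X'$ be free c.p.e.\ actions. Then $\cR_\Lambda\subseteq\cR_\Gamma$ is isomorphic to $\cR_{\Lambda'}\subseteq\cR_{\Gamma'}$ if and only if there is an isomorphism $\delta:\Gamma/K\to\Gamma'/K'$ taking $\Lambda/K$ onto $\Lambda'/K'$ such that
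\begin{enumerate}[(a)]
\item either $K$ and $K'$ are both infinite,
\item or $\abs K=\abs{K'}<\infty$ and the actions on $X/K$ and $X'/K'$ are conjugate via $\delta$.
\end{enumerate}
\end{theoremi}

Without the c.p.e.\ assumption the inclusion can forget the group (see the remark at the end of Section~\ref{sec: relations}), but it never forgets the entropy.

\begin{theoremi}[see Sec.~\ref{sec: entropy invariance}]\label{thmi: entropy}
Let $(\Gamma,\Lambda)$ and $(\Gamma',\Lambda')$ be algebraic pairs of countably infinite amenable groups, with trivial cores. If two free ergodic p.m.p.\ actions of $\Gamma$ and $\Gamma'$ yield isomorphic inclusions $\cR_\Lambda\subseteq\cR_\Gamma$ and $\cR_{\Lambda'}\subseteq\cR_{\Gamma'}$, then they have the same entropy.
\end{theoremi}

The mechanism behind these results is easiest to see in the following statement, where the acting group is not assumed to be linear. A cocycle with values in a countable linear group $\Delta$ is \emph{Zariski dense} if it is not cohomologous to a cocycle with values in a proper Zariski closed subgroup of $\Delta$.

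\begin{theoremi}[see Sec.~\ref{sec: untwisting}]\label{thmi: cocycle}
Let $\Gamma\act X$ be a free c.p.e.\ action of a countable amenable group, and let $c:\Gamma\times X\to\Delta$ be a Zariski dense cocycle into a countable linear group. Suppose that on some infinite subgroup of $\Gamma$, the cocycle takes its values in a Zariski closed subgroup of $\Delta$ with trivial core. Then $c$ is cohomologous to a homomorphism.
\end{theoremi}

Let us describe our approach. An isomorphism of inclusions gives, for almost every $x$, a bijection $f_x:\Gamma/\Lambda\to\Gamma'/\Lambda'$. When $\Gamma'/\Lambda'$ lies in a projective space, we view $f_x$ as a random configuration of points indexed by $\Gamma/\Lambda$. A Følner set $F$ meets only $o(\abs F)$ cosets of $\Lambda$. So the $\abs F$ translates of a given algebraic relation between these points involve only $o(\abs F)$ unknowns. By the zero-pattern bound of Rónyai, Babai and Ganapathy \cite{RBG01}, their truth values can be distributed in only $e^{o(\abs F)}$ ways. The configuration thus defines a factor of zero entropy, and for a c.p.e.\ action it must be deterministic.

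In Theorem~\ref{thmi: main} nothing is known about $\Gamma'$, so there is no algebraic geometry to use on that side. Following an idea of Furman \cite{Fur99}, we compose the isomorphism with an independent copy of its inverse. The resulting action need not be c.p.e. However, the disjointness of c.p.e.\ actions from zero entropy ones shows that each value of $f_x$ can be guessed, up to boundedly many choices, from nearby values. A second entropy count then finishes the proof. The passage to von Neumann algebras is an application of results of Popa \cite{Pop06} and Houdayer--Popa--Vaes \cite{HPV13}.

We should mention other ways in which rigidity has entered the amenable world. One can impose integrability conditions on orbit equivalences, as in Belinskaya's theorem \cite{Bel68} or Austin's theorem on entropy \cite{Aus16}. We impose no such condition. One can encode actions of non-amenable groups in finite index hyperfinite subfactors \cite{BNP07}, whereas the groups we recover are amenable. Finally, Theorem~\ref{thmi: main} is close in spirit to a conjecture made by Neshveyev and Størmer \cite{NS02} about a different inclusion, namely $L\Gamma\subseteq\LL^\infty(X)\rtimes\Gamma$ for abelian $\Gamma$. We do not know how far linearity can be relaxed.

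\begin{question}
Does Theorem~\ref{thmi: main} hold for every finitely generated solvable group $\Gamma$ and every infinite subgroup $\Lambda$ having finitely many conjugates with trivial intersection?
\end{question}

Section~\ref{sec: prelim} contains preliminaries and reduces our problem to the study of the bijections $f_x$. Section~\ref{sec: zero} contains the entropy count and the proof of Theorem~\ref{thmi: cocycle}. Theorem~\ref{thmi: main} is proved in Section~\ref{sec: superrigidity}, and Theorems~\ref{thmi: classification} and~\ref{thmi: entropy} in Section~\ref{sec: last}.

\section{Preliminaries}\label{sec: prelim}

We discard null sets freely. Given countable groups $\Lambda\leq\Gamma$, we write $V=\Gamma/\Lambda$, with base point $o=\Lambda$, and we denote the core by $K$. We view $\Gamma/K$ as a group of permutations of $V$. Primed letters refer to a second pair $\Lambda'\leq\Gamma'$. Maps are applied to finite tuples coordinatewise. Cocycles satisfy $c(\gamma_1\gamma_2,x)=c(\gamma_1,\gamma_2x)c(\gamma_2,x)$.

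\subsection{Følner sets and entropy}

Let $\Gamma$ be a countably infinite amenable group. We use \textbf{right Følner sequences}: sequences $(F_n)$ of nonempty finite sets with $\abs{F_n\gamma\bigtriangleup F_n}=o(\abs{F_n})$ for all $\gamma\in\Gamma$.

Suppose that $\Gamma$ has a finite symmetric generating set $\Sigma$. Then the $F_n$ can be chosen to contain $1$ and to be connected in the Cayley graph with edges $\{\gamma,\gamma s\}$, $s\in\Sigma$. Indeed, both the cardinality and the number of outgoing edges of a finite set are additive over its connected components. So some component has an isoperimetric ratio at most that of the whole set, and we can translate this component on the left.

\begin{lemma}\label{lem: few cosets}
If $\Lambda$ is infinite and $T\subseteq V$ is finite, then $\abs{F_nT}=o(\abs{F_n})$.
\end{lemma}
\begin{proof}
Let $v\in V$ and let $L$ be a nonempty finite subset of its stabilizer. Every fiber of the surjection $F_nL\to F_nv$, $\gamma\mapsto\gamma v$, has at least $\abs L$ elements. Hence $\abs{F_nv}\leq(1+o(1))\abs{F_n}/\abs L$, and $\abs L$ can be taken arbitrarily large.
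\end{proof}

Given a p.m.p.\ action and a finite partition $\cP$, we put $\cP^F=\bigvee_{\gamma\in F}\gamma\cP$. The limit $h(\cP)=\lim_nH(\cP^{F_n})/\abs{F_n}$ does not depend on the Følner sequence, and the entropy of the action is $\sup_\cP h(\cP)$ (see \cite[Chap.~9]{KL16}). We say that a \textbf{set has zero entropy} if $h(\cP)=0$ for the partition $\cP$ into this set and its complement. In a c.p.e.\ action, such a set is null or conull.

Rudolph and Weiss proved that free c.p.e.\ actions have the following property \cite[Thm.~2.3]{RW00}. For every finite partition $\cQ$ and every $\epsilon>0$ there is a finite set $L\subseteq\Gamma$ such that
\begin{equation}\label{eq: RW}
H(\cQ^E)\geq\abs E(H(\cQ)-\epsilon)
\end{equation}
for every finite $E\subseteq\Gamma$ whose distinct elements satisfy $\gamma_1\inv\gamma_2\notin L$. In particular these actions are mixing, so every infinite subgroup acts ergodically. We also need the following form of the disjointness theorem of Glasner, Thouvenot and Weiss \cite{GTW00}, and we include a proof since $Z$ need not be ergodic.

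\begin{lemma}\label{lem: disjoint}
Let $\Gamma\act Z$ be a p.m.p.\ action with a free c.p.e.\ factor $X$. Then every subset of $Z$ of zero entropy is independent of this factor.
\end{lemma}
\begin{proof}
Suppose $h(\cP)=0$, let $\cQ$ be a finite partition coming from $X$, and let $\epsilon>0$. Take $L$ as above, symmetric and containing $1$. A maximal subset $E_n\subseteq F_n$ satisfying the above spacing condition has $\abs{E_n}\geq\abs{F_n}/\abs L$. By \eqref{eq: RW},
\[
\abs{E_n}(H(\cQ)-\epsilon)\leq H(\cQ^{E_n})\leq H(\cP^{F_n})+\abs{E_n}H(\cQ\mid\cP).
\]
Divide by $\abs{E_n}$, let $n\to\infty$ and then $\epsilon\to0$. We get $H(\cQ\mid\cP)=H(\cQ)$, so $\cP$ and $\cQ$ are independent.
\end{proof}

\subsection{Algebraic pairs}

\begin{definition}
A pair of countable groups $\Lambda\leq\Gamma$ is \textbf{algebraic} if there are an algebraically closed field $k$, a homomorphism $\rho:\Gamma\to\GL_d(k)$ and a Zariski closed subgroup $H\leq\GL_d(k)$ such that $\Lambda=\rho\inv(H)$.
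\end{definition}

A linear group and a Zariski closed subgroup of it form an algebraic pair. By Chevalley's theorem \cite[Thm.~5.1]{Bor91}, $H$ is the stabilizer of a line in a rational representation of $\GL_d(k)$. We can therefore identify $V$ with a $\Gamma$-orbit in a projective space $\PP=\PP(k^N)$, on which $\Gamma$ acts through a homomorphism to $G=\GL_N(k)$. These data involve countably many scalars, so we may assume that $k$ is countable and algebraically closed. We call $G\act\PP$ a \textbf{projective model} of the pair. Both $G$ and $\PP$ are countable, and each $G$-orbit in $\PP^r$ is Zariski locally closed \cite[Prop.~1.8]{Bor91}.

\begin{lemma}\label{lem: noether}
In a projective model, the following hold.
\begin{enumerate}[(a)]
\item There is a finite set $B\subseteq V$ such that every element of $G$ which fixes $B$ pointwise fixes $V$ pointwise. In particular the pointwise stabilizer of $B$ in $\Gamma$ is $K$.
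\item Let $f_1,f_2$ be maps from a countable set to $\PP$. If $f_1(\bv)$ and $f_2(\bv)$ are in the same $G$-orbit for every finite tuple $\bv$, then $f_2\in Gf_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Decreasing sequences of Zariski closed subsets of $G$ are eventually constant. For (a), apply this to the pointwise stabilizers of finite sets increasing to $V$. For (b), apply it to the nonempty sets $\{g\in G\colon gf_1(\bv)=f_2(\bv)\}$, where $\bv$ runs through the initial segments of an enumeration of the domain.
\end{proof}

\subsection{From inclusions to bijections between coset spaces}\label{sec: bijections}

\begin{definition}
Let $\Gamma\act Z$ be a p.m.p.\ action and let $c:\Gamma\times Z\to\Delta$ be a cocycle, where $\Delta$ is a countable group acting on a countable set $W$. A measurable family of maps $f_z:V\to W$ is \textbf{$c$-equivariant} if
\[
f_{\gamma z}(\gamma v)=c(\gamma,z)f_z(v)\qquad(\gamma\in\Gamma,\ v\in V,\ z\in Z).
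\]
For $\bv\in V^r$ and a $\Delta$-invariant set $O\subseteq W^r$, we then put $Z(\bv,O)=\{z\in Z\colon f_z(\bv)\in O\}$.
\end{definition}

The cocycle disappears when we translate these sets:
\begin{equation}\label{eq: translate}
\gamma Z(\bv,O)=Z(\gamma\bv,O).
\end{equation}
If $c:\Gamma\times X\to\Gamma'$ is a cocycle with $c(\Lambda\times X)\subseteq\Lambda'$, the cocycle identity shows that
\begin{equation}\label{eq: def f}
f_x(\gamma\Lambda)=c(\gamma\inv,x)\inv\Lambda'
\end{equation}
is a well-defined $c$-equivariant family of maps $V\to V'$, with $f_x(o)=o'$.

We say that this family is \textbf{deterministic} if there are a map $f:V\to V'$ and a measurable $\beta:X\to\Gamma'$ such that $f_x=\beta(x)f$ almost everywhere. Replacing $f$ by one of the $f_x$, we can then assume that $f(o)=o'$, so that $\beta$ takes values in $\Lambda'$. The cocycle $\tilde c(\gamma,x)=\beta(\gamma x)\inv c(\gamma,x)\beta(x)$ then satisfies
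\begin{equation}\label{eq: untwisted}
f(\gamma v)=\tilde c(\gamma,x)f(v).
\end{equation}

Now let $\Gamma\act(X,\mu)$ and $\Gamma'\act(X',\mu')$ be free p.m.p.\ actions.

\begin{definition}
Let $Y\subseteq X$ meet almost every $\Lambda$-orbit and let $Y'\subseteq X'$ meet almost every $\Lambda'$-orbit. A \textbf{stable isomorphism} between $\cR_\Lambda\subseteq\cR_\Gamma$ and $\cR_{\Lambda'}\subseteq\cR_{\Gamma'}$ is an isomorphism $\theta:Y\to Y'$ between the restricted inclusions, for the normalized measures. Its \textbf{compression} is $t=\mu(Y)/\mu'(Y')$.
\end{definition}

Fix such a $\theta$ for the rest of this section. Extend it to $X$ by $\theta(x)=\theta(\lambda_xx)$, where $\lambda_x\in\Lambda$ is chosen measurably so that $\lambda_xx\in Y$, with $\lambda_x=1$ on $Y$. Then $X$ is a countable union of sets on which $\theta$ is injective and divides the measure by $t$. Moreover $\theta$ induces a bijection between $\Gamma$-orbits and $\Gamma'$-orbits, and a bijection between $\Lambda$-orbits and $\Lambda'$-orbits.

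Define a cocycle by $\theta(\gamma x)=c(\gamma,x)\theta(x)$, and let $(f_x)$ be given by \eqref{eq: def f}. The map $\gamma\Lambda\mapsto\Lambda\gamma\inv x$ identifies $V$ with the set of $\Lambda$-orbits in $\Gamma x$, and similarly for $V'$ and $\theta(x)$. Under these identifications $f_x$ is the map induced by $\theta$. So \emph{$f_x$ is a bijection}; in the language of \cite{FSZ89}, it compares the two index cocycles. In the same way $\theta\inv:Y'\to Y$ yields a cocycle $c':\Gamma'\times X'\to\Gamma$ and a $c'$-equivariant family of bijections $g_y:V'\to V$. For $x\in Y$ we have $g_{\theta(x)}=f_x\inv$.

\begin{lemma}\label{lem: finite stabilizer}
If some finite set $B\subseteq V$ has finite pointwise stabilizer $\Gamma_B$ in $\Gamma$, then some finite subset of $V'$ has finite pointwise stabilizer in $\Gamma'$. In particular $K'$ is finite.
\end{lemma}
\begin{proof}
Choose $E\subseteq Y$ of positive measure on which the restriction of $f_x$ to $B$ is a fixed map $a$. Let $\Delta$ be the pointwise stabilizer of $a(B)$ in $\Gamma'$. Suppose that $x,y\in E$ and $\theta(y)\in\Delta\theta(x)$. Then $y=\gamma x$ with $c(\gamma,x)\in\Delta$, so for $v\in B$,
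\[
f_y(\gamma v)=c(\gamma,x)a(v)=a(v)=f_y(v).
\]
Hence $\gamma\in\Gamma_B$. Every $\Delta$-orbit therefore meets $\theta(E)$ in at most $\abs{\Gamma_B}$ points. Since $\Delta$ acts freely and preserves $\mu'$, we get $\abs\Delta\mu'(\theta(E))\leq\abs{\Gamma_B}$.
\end{proof}

\begin{lemma}\label{lem: conjugacy}
Suppose that $(f_x)$ is deterministic, with $f$ and $\beta$ as above. Then $\delta(\gamma)=f\gamma f\inv$ defines an injective homomorphism $\delta:\Gamma/K\to\Gamma'/K'$, with $\delta\inv(\Lambda'/K')=\Lambda/K$.

If moreover $K$ and $K'$ are finite, there is an injective $\delta$-equivariant map $\pi:X/K\to X'/K'$ which scales the measure by a constant and has the following properties.
\begin{enumerate}[(a)]
\item The point $\pi(Kx)$ is in the $\Lambda'$-orbit of $K'\theta(x)$.
\item The translates of $\pi(X/K)$ by representatives of the left cosets of $\delta(\Gamma/K)$ partition $X'/K'$. In other words, the action on $X'/K'$ is induced from $\delta(\Gamma/K)\act\pi(X/K)$.
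\item We have $t=[\Gamma'/K':\delta(\Gamma/K)]\cdot\abs{K'}/\abs K$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq: untwisted}, the permutation $f\gamma f\inv$ is the image of $\tilde c(\gamma,x)$ in $\Gamma'/K'$. Since $f(o)=o'$, the first assertion follows.

Put $\tilde\theta(x)=\beta(x)\inv\theta(x)$, so that $\tilde\theta(\gamma x)=\tilde c(\gamma,x)\tilde\theta(x)$. Then $\pi(Kx)=K'\tilde\theta(x)$ is well defined, is $\delta$-equivariant, and satisfies (a). Suppose that $\gamma'\pi(Kx)=\pi(Ky)$ for some $\gamma'\in\Gamma'/K'$. Then $y=\gamma x$ for some $\gamma\in\Gamma$, and $\gamma'=\delta(\gamma K)$ because $\Gamma'/K'$ acts freely on $X'/K'$. This shows that $\pi$ is injective and that the translates in (b) are disjoint. They cover $X'/K'$ because $\theta(X)$ meets every $\Gamma'$-orbit.

On sets where they are injective, the two quotient maps multiply the measure by $\abs K$ and $\abs{K'}$. Piecewise, $\tilde\theta$ divides it by $t$. So the injective map $\pi$ multiplies the measure by $\abs{K'}/(t\abs K)$, and (c) follows from (b).
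\end{proof}

\section{Zero entropy and cocycle superrigidity}\label{sec: zero}

In this section $\Gamma$ is any countable amenable group and $\Lambda$ is any infinite subgroup.

\subsection{Counting configurations}

The \textbf{zero-pattern} of a list of polynomials at a point is the set of indices of those which vanish there. We recall the bound we need along with its short proof.

\begin{lemma}[Rónyai--Babai--Ganapathy \cite{RBG01}]\label{lem: RBG}
Over any field, $m$ polynomials of degree at most $D$ in $\ell$ variables have at most $\binom{\ell+mD}{\ell}$ zero-patterns.
\end{lemma}
\begin{proof}
Choose a point $\xi_j$ for each pattern, and let $p_j$ be the product of the polynomials from the list which do not vanish at $\xi_j$. Then $p_j(\xi_i)\neq0$ if and only if the pattern at $\xi_i$ is contained in the pattern at $\xi_j$. So for a suitable ordering, the matrix $(p_j(\xi_i))$ is triangular with nonzero diagonal. The $p_j$ are thus linearly independent polynomials of degree at most $mD$.
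\end{proof}

\begin{proposition}\label{prop: zero entropy}
Let $k$ be a countable algebraically closed field, $G=\GL_N(k)$ and $\PP=\PP(k^N)$. Let $\Gamma\act Z$ be any p.m.p.\ action, $c:\Gamma\times Z\to G$ a cocycle, and $f_z:V\to\PP$ a $c$-equivariant family. Then for every $\bv\in V^r$ and every $G$-orbit $O\subseteq\PP^r$, the set $Z(\bv,O)$ has zero entropy.
\end{proposition}
\begin{proof}
Since $O$ is locally closed, there are polynomials $q_1,\dots,q_s$ on $(k^N)^r$, of degree at most some $D$, whose zero-pattern at a tuple of nonzero vectors decides whether the corresponding tuple of lines is in $O$.

Let $\cP$ be the partition defined by $Z(\bv,O)$, let $T$ be the set of entries of $\bv$, and let $F\subseteq\Gamma$ be finite. Put $\ell=N\abs{FT}$. Given $z\in Z$, choose a nonzero vector $\xi_w$ in the line $f_z(w)$ for each $w\in FT$. This gives a point $\xi\in(k^N)^{FT}=k^\ell$. By \eqref{eq: translate}, the atom of $\cP^F$ containing $z$ is determined by the zero-pattern at this point of the $s\abs F$ polynomials
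\[
\xi\mapsto q_i(\xi_{\gamma v_1},\dots,\xi_{\gamma v_r})\qquad(1\leq i\leq s,\ \gamma\in F).
\]
These polynomials do not depend on $z$. Writing $\eta=\ell/\abs F$, Lemma~\ref{lem: RBG} and the inequality $\binom ab\leq(ea/b)^b$ yield
\[
\frac{H(\cP^F)}{\abs F}\leq\frac1{\abs F}\log\binom{\ell+sD\abs F}{\ell}\leq\eta\log\left(e\Big(1+\frac{sD}\eta\Big)\right).
\]
Along a Følner sequence $\eta\to0$ by Lemma~\ref{lem: few cosets}, so $h(\cP)=0$.
\end{proof}

\subsection{Untwisting cocycles}\label{sec: untwisting}

\begin{proposition}\label{prop: deterministic}
Let $\Gamma\act X$ be a free c.p.e.\ action, let $(\Gamma',\Lambda')$ be an algebraic pair, and let $c:\Gamma\times X\to\Gamma'$ be a cocycle with $c(\Lambda\times X)\subseteq\Lambda'$. Then the family $(f_x)$ defined by \eqref{eq: def f} is deterministic.
\end{proposition}
\begin{proof}
Take a projective model $G\act\PP$ of $(\Gamma',\Lambda')$. By Proposition~\ref{prop: zero entropy}, each of the countably many sets $X(\bv,O)$, where $O$ is a $G$-orbit, is null or conull. So on a conull set, the $G$-orbit of $f_x(\bv)$ is independent of $x$ for every $\bv$. By Lemma~\ref{lem: noether}(b), almost all the maps $f_x$ lie in a single $G$-orbit, which is countable.

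The map $x\mapsto\Gamma'f_x$ thus takes countably many values. Since $\Gamma'f_{\gamma x}=\Gamma'f_x\gamma\inv$, its level sets are permuted by $\Gamma$. A level set of positive measure has finitely many translates, so it has zero entropy and is conull.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi: cocycle}]
Suppose that $c(\Lambda\times X)\subseteq H$, where $\Lambda$ is infinite and $H$ is Zariski closed in $\Delta$ with trivial core. Proposition~\ref{prop: deterministic} gives a map $f:V\to\Delta/H$ with $f(o)=H$ and a cocycle $\tilde c$, cohomologous to $c$, which satisfies \eqref{eq: untwisted}.

Let $H_0\leq H$ be the pointwise stabilizer of $f(V)$. It is an intersection of conjugates of $H$, so it is Zariski closed in $\Delta$, and hence so is its normalizer. Each $\tilde c(\gamma,x)$ maps $f(V)$ onto itself and so normalizes $H_0$. By Zariski density $H_0$ is normal in $\Delta$, hence trivial. Thus \eqref{eq: untwisted} determines $\tilde c(\gamma,x)$ uniquely, and $\tilde c$ does not depend on $x$.
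\end{proof}

\section{Superrigidity}\label{sec: superrigidity}

\subsection{Inclusions of equivalence relations}\label{sec: relations}

In Proposition~\ref{prop: deterministic} the target pair was algebraic. We now assume this of the source only.

\begin{theorem}\label{thm: superrigid}
Let $(\Gamma,\Lambda)$ be an algebraic pair with trivial core, where $\Gamma$ is finitely generated and amenable and $\Lambda$ is infinite. Let $\Gamma\act(X,\mu)$ be a free c.p.e.\ action. Let $\Lambda'\leq\Gamma'$ be countable groups, $\Gamma'\act(X',\mu')$ a free p.m.p.\ action, and $\theta$ a stable isomorphism of compression $t$ between the two inclusions.

Then $K'$ is finite and the family $(f_x)$ is deterministic, so that all the conclusions of Lemma~\ref{lem: conjugacy} hold. In particular $t$ is an integer. If $t=1$, there are an isomorphism $\delta:\Gamma\to\Gamma'$ with $\delta(\Lambda)=\Lambda'$ and a $\delta$-equivariant isomorphism $\pi:(X,\mu)\to(X',\mu')$ such that $\pi(x)\in\Lambda'\theta(x)$ almost everywhere.
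\end{theorem}

\begin{proof}
We use the notation of Section~\ref{sec: bijections}. Fix a projective model $G\act\PP$ of $(\Gamma,\Lambda)$ and a finite set $B\subseteq V$ as in Lemma~\ref{lem: noether}(a). By Lemma~\ref{lem: finite stabilizer}, some finite set $B'\subseteq V'$ has finite pointwise stabilizer in $\Gamma'$, and $K'$ is finite.

Let $\Gamma$ act on $(Z,\nu)=(X\times X',\mu\otimes\mu')$ by $\gamma(x,y)=(\gamma x,c(\gamma,x)y)$. This action preserves $\nu$ and has $X$ as a factor. The bijections
\[
\varphi_{(x,y)}=g_y\circ f_x:V\to V\subseteq\PP
\]
form an equivariant family for the cocycle $(\gamma,(x,y))\mapsto c'(c(\gamma,x),y)\in\Gamma$. By Proposition~\ref{prop: zero entropy} and Lemma~\ref{lem: disjoint}, the associated sets $Z(\bv,O)$ are independent of the first coordinate. Together with \eqref{eq: translate}, this shows that for almost every $x$, all tuples $\bv$, all $G$-orbits $O$ and all $\gamma\in\Gamma$,
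\begin{equation}\label{eq: independence}
\mu'\big(\{y\in X'\colon g_y(f_x(\gamma\bv))\in O\}\big)=\nu(Z(\bv,O)).
\end{equation}
We deduce from this that $f_x$ is locally predictable.

\begin{claim}
There are a tuple $\bu\in V^r$, constants $C_v<\infty$ for $v\in V$, and sets $D_v(\ba)\subseteq V'$ for $v\in V$ and $\ba\in(V')^r$, such that $\abs{D_v(\ba)}\leq C_v$ and, for almost every $x$,
\begin{equation}\label{eq: predict}
f_x(\gamma v)\in D_v(f_x(\gamma\bu))\qquad\text{for all }\gamma\in\Gamma,\ v\in V.
\end{equation}
\end{claim}
\begin{cproof}
Each $\varphi_z$ maps $V$ onto $V$. So we can choose $\bu$ such that the set $Z_0$ of those $z$ for which all points of $B$ appear in $\varphi_z(\bu)$ has positive measure. Given $v\in V$, choose a $G$-orbit $O_v\subseteq\PP^{r+1}$ such that $Z((\bu,v),O_v)$ meets $Z_0$ in positive measure. Let $\alpha_v=\nu(Z((\bu,v),O_v))>0$.

The orbit $O_v$ contains a tuple whose first $r$ entries include $B$ and whose last entry is in $V$. By the choice of $B$, an element of $G$ fixing the first $r$ entries of this tuple also fixes the last one. Hence every element of $O_v$ is determined by its first $r$ entries. As each $g_y$ is injective, it follows that for fixed $\ba\in(V')^r$ the sets
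\[
E_v(\ba,w)=\{y\in X'\colon(g_y(\ba),g_y(w))\in O_v\},\qquad w\in V',
\]
are pairwise disjoint. So the set $D_v(\ba)=\{w\in V'\colon\mu'(E_v(\ba,w))\geq\alpha_v\}$ has at most $C_v=1/\alpha_v$ elements. Finally \eqref{eq: predict} follows from \eqref{eq: independence}, applied to the tuple $(\bu,v)$ and the orbit $O_v$.
\end{cproof}

We return to $X$. Let $\bv$ be a tuple in $V$ and let $O'$ be a $\Gamma'$-orbit of tuples in $V'$ of the same length. We will show that $X(\bv,O')$ has zero entropy. Let $T\subseteq V$ be the set of entries of $\bu$ and $\bv$, let $\Sigma$ be a finite symmetric generating set of $\Gamma$, and let $C=\max\{C_v\colon v\in T\cup\Sigma T\}$.

Let $F\subseteq\Gamma$ be a finite connected set containing $1$. Enumerate it as $\gamma_1=1,\gamma_2,\dots$, so that each $\gamma_j$ with $j>1$ is of the form $\gamma_is$ with $i<j$ and $s\in\Sigma$. List the points of $FT$ without repetition: first those of $T$, then the new points of $\gamma_2T$, and so on. By \eqref{eq: predict}, for $v\in T$ we have $f_x(v)\in D_v(f_x(\bu))$, and when $\gamma_j=\gamma_is$ we have
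\[
f_x(\gamma_jv)\in D_{sv}(f_x(\gamma_i\bu)).
\]
The entries of $\gamma_i\bu$ come before the new points of $\gamma_jT$ in our list. So once $f_x(\bu)$ is known, each successive value of $f_x$ lies in a set of size at most $C$ determined by the previous ones. Given $f_x(\bu)$, there are thus at most $C^{\abs{FT}}$ possibilities for the restriction of $f_x$ to $FT$.

Let $\cP$ be the partition defined by $X(\bv,O')$. By \eqref{eq: translate}, this restriction determines the atom of $\cP^F$ containing $x$. Given $\epsilon>0$, choose a set of measure at least $1-\epsilon$ on which $f_x(\bu)$ takes a finite number $J$ of values. Conditioning on this set and on its complement gives
\[
H(\cP^F)\leq\log2+\log J+\abs{FT}\log C+\epsilon\abs F\log2 .
\]
Let $F$ run through a Følner sequence of connected sets containing $1$. Lemma~\ref{lem: few cosets} yields $h(\cP)\leq\epsilon\log 2$, and so $h(\cP)=0$.

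Since the action is c.p.e., there is a conull set $X_0$ on which the $\Gamma'$-orbit of $f_x(\bv)$ is constant for every $\bv$. Fix $x_0\in X_0$ and put $f=f_{x_0}$. For $x\in X_0$, the sets
\[
\{\gamma'\in\Gamma'\colon\gamma'f(\bv)=f_x(\bv)\}
\]
are nonempty and decrease as $\bv$ runs through the initial segments of an enumeration of $V$. They are finite as soon as $\bv$ contains $f\inv(B')$. So their intersection is nonempty, that is, $f_x\in\Gamma'f$. The family $(f_x)$ is therefore deterministic.

Lemma~\ref{lem: conjugacy} now gives $t=[\Gamma'/K':\delta(\Gamma)]\cdot\abs{K'}$. If $t=1$, then $K'$ is trivial and $\delta$ is onto, and the last assertion follows from the same lemma.
\end{proof}

The \textbf{fundamental group} of an inclusion of ergodic relations is the group of compressions of its stable isomorphisms with itself.

\begin{corollary}\label{cor: stabilizer}
Let $\Lambda\leq\Gamma\act X$ be as in Theorem~\ref{thm: superrigid}, and identify $\cR_\Gamma$ with $\cR_0$. Then $\cR_\Lambda\subseteq\cR_0$ has trivial fundamental group. The stabilizer of $\cR_\Lambda$ in $\Aut(\cR_0)$ is $[\cR_\Lambda]\cdot\mathcal N$, where $[\cR_\Lambda]$ is the full group and $\mathcal N$ is the group of p.m.p.\ transformations which normalize both $\Gamma$ and $\Lambda$.
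\end{corollary}
\begin{proof}
If $t$ is in the fundamental group, both $t$ and $1/t$ are integers. If $\theta\in\Aut(\cR_0)$ preserves $\cR_\Lambda$, the theorem gives $\pi\in\mathcal N$ with $\theta\pi\inv\in[\cR_\Lambda]$. The reverse inclusion is clear.
\end{proof}

\begin{remark}
Amenability cannot be removed from Theorem~\ref{thmi: main}. Take a Bernoulli shift of the free group $\langle a,b\rangle$ and $\Lambda=\langle a\rangle$, which is a centralizer and hence Zariski closed. By Dye's theorem we can replace the transformation $a$ by an odometer with the same orbits. This gives a free action with the same inclusion which is no longer mixing.

Complete positive entropy cannot be removed either. For an abelian group $H$ of order $4$, let $H\wr\Z$ act on $H^\Z$ by shifting and by translating finitely many coordinates. This action is essentially free, and $\Lambda=\Z$ acts ergodically. The resulting inclusion does not depend on the group law of $H$, although the two possible groups $H\wr\Z$ are not isomorphic.
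\end{remark}

\subsection{Subfactors}

We write $A=\LL^\infty(X)$, $N=A\rtimes\Lambda$ and $M=A\rtimes\Gamma$, with canonical unitaries $(u_\gamma)$, and we denote Popa's intertwining relation by $\prec$. We use two known results, in which the action is free and ergodic and $p\in A$ is a nonzero projection.
\begin{itemize}
\item If $P$ is a Cartan subalgebra of $pMp$ and $P\prec_MA$, then $P$ and $Ap$ are unitarily conjugate in $pMp$ \cite[Thm.~A.1]{Pop06}.
\item If $P\subseteq pMp$ is regular, one can attach to each subgroup $\Delta\leq\Gamma$ a projection $z(\Delta)\in M\cap(A\rtimes\Delta)'$ which is nonzero exactly when $P\prec_MA\rtimes\Delta$. These projections satisfy $z(\gamma\Delta\gamma\inv)=u_\gamma z(\Delta)u_\gamma^*$ and $z(\Delta_1\cap\Delta_2)=z(\Delta_1)z(\Delta_2)$ \cite[Sec.~4, Prop.~6]{HPV13}.
\end{itemize}

\begin{proposition}\label{prop: cartan}
Let $\Gamma\act X$ be a free p.m.p.\ action. Suppose that $\Lambda$ acts ergodically and that finitely many conjugates of $\Lambda$ have trivial intersection. If $P$ is a Cartan subalgebra of both $pNp$ and $pMp$, then $P$ is conjugate to $Ap$ by a unitary of $pNp$.
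\end{proposition}
\begin{proof}
Since $A$ is maximal abelian in $M$ and $\Lambda$ acts ergodically, the commutant of $N$ in $M$ is trivial. We have $z(\Lambda)\neq0$ because $P\subseteq pNp$, so $z(\Lambda)=1$. The same then holds for the conjugates of $\Lambda$ and for their finite intersections. Thus $P\prec_MA$, and there is a unitary $w\in pMp$ with $wPw^*=Ap$.

Choose $\gamma\in\Gamma$ such that $a=E_N(u_\gamma^*w)\neq0$, where $E_N$ is the conditional expectation onto $N$. For $b\in P$, the element $\sigma(b)=u_\gamma^*wbw^*u_\gamma$ belongs to $A$, so
\[
ab=E_N(u_\gamma^*wb)=E_N(\sigma(b)u_\gamma^*w)=\sigma(b)a .
\]
Hence $P\prec_NA$. We conclude by applying Popa's theorem again, this time in the factor $N$.
\end{proof}

\begin{corollary}\label{cor: subfactor}
Theorem~\ref{thmi: main} holds. Moreover, under its hypotheses, $N\subseteq M$ is an irreducible hyperfinite subfactor with trivial fundamental group: if $p,q\in N$ are projections and $pNp\subseteq pMp$ is isomorphic to $qNq\subseteq qMq$, then $p$ and $q$ have the same trace.
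\end{corollary}
\begin{proof}
The implication (i)$\Rightarrow$(iii) is part of Theorem~\ref{thm: superrigid}, and (iii)$\Rightarrow$(ii) is clear. Assume (ii). Proposition~\ref{prop: cartan} applies, since the action is mixing and by Lemma~\ref{lem: noether}(a). So after composing with conjugation by a unitary of $N$, the given isomorphism takes $\LL^\infty(X')$ onto $A$. The underlying isomorphism of probability spaces is an orbit equivalence for both the large and the small groups, since each orbit relation is recovered from the normalizer of the Cartan subalgebra \cite{FM77}. This is (i).

For the last assertion, $N$ is a II$_1$ factor, so we may assume that $p,q\in A$. The same argument then gives a stable isomorphism of $\cR_\Lambda\subseteq\cR_\Gamma$ with itself whose compression is the ratio of the traces. Corollary~\ref{cor: stabilizer} shows that this ratio is $1$.
\end{proof}

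\section{Classification and entropy}\label{sec: last}

\subsection{Inclusions with an arbitrary core}\label{sec: classification}

The flexible half of Theorem~\ref{thmi: classification} is essentially known, see \cite{FSZ89,Dan98}. We derive it from the uniqueness theorem for cocycles with dense range \cite{GS94,Dan98}, which we need in the following form. Let $q:\cR\to Q$ and $q':\cR'\to Q$ be cocycles from ergodic hyperfinite type II$_1$ relations to a countable group, both with ergodic skew product. Then there are an isomorphism $\theta:\cR\to\cR'$ and a measurable $Q$-valued function $\beta$ such that $q'(\theta y,\theta x)=\beta(y)q(y,x)\beta(x)\inv$.

\begin{proof}[Proof of Theorem~\ref{thmi: classification}]
Let $\theta$ be an isomorphism between the inclusions. By Proposition~\ref{prop: deterministic}, both families $(f_x)$ and $(g_y)$ are deterministic, with associated bijections $f$ and $g$. By Lemma~\ref{lem: conjugacy}, conjugation by $f$ is an embedding $\delta:\Gamma/K\to\Gamma'/K'$, and conjugation by $g$ maps $\Gamma'/K'$ into $\Gamma/K$. Since $g_{\theta(x)}=f_x\inv$, we have $f\inv\in\Gamma g\Gamma'$. So conjugation by $f\inv$ also maps $\Gamma'/K'$ into $\Gamma/K$. Thus $\delta$ is onto, and it takes $\Lambda/K$ onto $\Lambda'/K'$.

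If one core is finite then so is the other, by Lemmas~\ref{lem: noether}(a) and~\ref{lem: finite stabilizer}. In that case Lemma~\ref{lem: conjugacy} with $t=1$ gives (b).

Conversely, assume (b). The relations $\cR_\Gamma$ and $\cR_\Lambda$ are the preimages of $\cR_{\Gamma/K}$ and $\cR_{\Lambda/K}$ under the projection $X\simeq(X/K)\times\{1,\dots,\abs K\}\to X/K$. The same holds on $X'$, so the conjugacy lifts to an isomorphism of inclusions.

Finally assume (a), and identify $\Gamma/K$ with $\Gamma'/K'$ via $\delta$; call this group $Q$. Define $q:\cR_\Gamma\to Q$ by $q(\gamma x,x)=\gamma K$, and define $q'$ likewise. The infinite groups $K$ and $K'$ act ergodically, so both skew products are ergodic. Let $\theta$ and $\beta$ be given by the uniqueness theorem.

On each level set $E=\beta\inv(\gamma K)$, define a map $S$ by first applying $\gamma$ and then moving $\gamma E$ back onto $E$ within the ergodic relation $\cR_K$. We obtain $S\in[\cR_\Gamma]$ with $q(Sx,x)=\beta(x)$, so that $q(Sy,Sx)=q'(\theta y,\theta x)$. The isomorphism $\theta S\inv$ thus carries $q$ to $q'$, and hence takes $\cR_\Lambda=q\inv(\Lambda/K)$ onto $\cR_{\Lambda'}$.
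\end{proof}

\subsection{Invariance of entropy}\label{sec: entropy invariance}

We use a second theorem of Rudolph and Weiss \cite[Thm.~2.6]{RW00}. Consider two free ergodic actions of amenable groups with the same orbits, and suppose that the orbit cocycles are measurable with respect to an invariant $\sigma$-algebra $\mathcal A$. Then the two actions have the same entropy relative to $\mathcal A$. We will modify the given orbit equivalence so that $\mathcal A$ can be taken of zero entropy on both sides.

\begin{proof}[Proof of Theorem~\ref{thmi: entropy}]
Let $\theta:X\to X'$ be an isomorphism between the inclusions. Endow $\Omega=\Gamma'\times X$ with the product $m$ of the counting measure and $\mu$, and with the commuting measure-preserving actions
\[
\gamma'(a,x)=(\gamma'a,x),\qquad\gamma(a,x)=(a\,c(\gamma,x)\inv,\gamma x).
\]
The set $\{1\}\times X$ is a fundamental domain for both. The actions $\Gamma\act\Omega/\Gamma'$ and $\Gamma'\act\Omega/\Gamma$ are the given ones, via $(a,x)\mapsto x$ and $(a,x)\mapsto a\theta(x)$. In particular $\Gamma\times\Gamma'$ acts ergodically on $\Omega$.

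Let $\Omega_0$ be the standard Borel space of bijections $V\to V'$, on which $\Gamma\times\Gamma'$ acts by $f\mapsto\gamma'f\gamma\inv$. The map $\Phi:\Omega\to\Omega_0$, $\Phi(a,x)=af_x$, is equivariant. We endow $\Omega_0$ with $\Phi_*m$.

The $\Gamma'$-action on $\Omega_0$ is free and has a Borel fundamental domain. Indeed, enumerate $V$. By Lemma~\ref{lem: noether}(a), each $f$ has a shortest initial segment $\bv$ such that $f(\bv)$ has trivial stabilizer in $\Gamma'$, and we require $f(\bv)$ to be a chosen representative of its $\Gamma'$-orbit. The same argument applied to $f\inv$ works for $\Gamma$. Both fundamental domains have measure $1$, because their preimages are fundamental domains in $\Omega$.

By ergodicity there is a bijection from the first domain onto the second which is piecewise given by elements of $\Gamma\times\Gamma'$. Applying only the $\Gamma'$-components to the first domain, we get a common fundamental domain $D_0\subseteq\Omega_0$. Then $D=\Phi\inv(D_0)$ is a common fundamental domain in $\Omega$.

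Identify $D$ with both $\Omega/\Gamma'$ and $\Omega/\Gamma$. This realizes the two given actions on $D$, with the same orbits: $\gamma$ and $\gamma'$ send $\omega\in D$ to the same point exactly when $\gamma'\Phi(\omega)\gamma\inv\in D_0$. So $\Phi:D\to D_0$ is a factor map for both actions, and the orbit cocycles are measurable with respect to this factor. By the Rudolph--Weiss theorem, the two actions have the same entropy relative to $D_0$. By symmetry, it only remains to prove the following.

\begin{claim}
The action of $\Gamma$ on $D_0\simeq\Omega_0/\Gamma'$ has zero entropy.
\end{claim}
\begin{cproof}
Take a projective model $G\act\PP$ of $(\Gamma',\Lambda')$. Consider the factor of $\Omega_0/\Gamma'$ which records the $G$-orbit of $f(\bv)$ for every tuple $\bv$. As a factor of $X$, it is generated by the sets $X(\bv,O)$, so it has zero entropy by Proposition~\ref{prop: zero entropy}. By Lemma~\ref{lem: noether}(b) and the countability of $G$, the map from $\Omega_0/\Gamma'$ to this factor is countable-to-one. Its conditional measures are thus atomic, and by ergodicity they are uniform on finite sets of a fixed size. Finite-to-one extensions do not increase entropy, so the claim follows.
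\end{cproof}

The relative entropies are therefore the absolute ones, which finishes the proof.
\end{proof}

\end{document}
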